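\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}
\title[Area and codimension]{Sharp area bounds for minimal surfaces of high codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barbosa and Viana showed that the area of the equatorial disk $D^k$ is isolated among the areas of free boundary minimal surfaces in the ball $B^n$. We find how this gap grows with the codimension. A surface which spans $\mathbb{R}^n$ has area at least $(1-Ck^{-1/2})\frac nk|D^k|$, and the factor $\frac nk$ is optimal. For closed minimal surfaces of dimension $k\geq 500$ which span $\Sp^n$, we prove the sharp bound $\frac{n+1}{k+1}|\Sp^k|$. In dimension two we prove a different sharp inequality, attained only by the equator and the Veronese surface.
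\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper is about the least area that a $k$-dimensional minimal surface needs in order to span the ambient space. We consider free boundary minimal surfaces in the unit ball $B^n$ and closed minimal surfaces in the unit sphere $\Sp^n$. Surfaces are compact and immersed, they need not be connected, and area is counted with multiplicity. A surface is \emph{full} if it lies in no hyperplane through the origin. Our starting point is the following result of Brendle \cite{B} and Barbosa--Viana \cite{BV}.

\begin{theorem}[Brendle, Barbosa--Viana]\label{gap}
A free boundary minimal surface $\Sigma^k$ in $B^n$ has $|\Sigma|\geq|D^k|$. There is $\varepsilon(k,n)>0$ such that $|\Sigma|\geq|D^k|+\varepsilon(k,n)$ unless $\Sigma$ is an equatorial disk.
\end{theorem}

The constant $\varepsilon(k,n)$ comes from compactness and has no explicit value. More is known in the sphere. For hypersurfaces, the optimal gap was found by Marques and Neves \cite{MN} when $k=2$, and in the recent preprint \cite{O} for all $k$. In higher codimension, Cheng, Li and Yau \cite{CLY} proved that the area of a full surface grows at least linearly with $n$. Their coefficient decays very fast with $k$. It was improved in \cite{DGL}, and then by Ge and Li \cite{GL}:

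\begin{theorem}[Ge--Li]\label{geli}
If $\Sigma^k$ is a full, closed, connected minimal surface in $\Sp^n$ and $2\leq k<n$, then
\[
|\Sigma|\geq \frac{4(k+1)^k}{(k+3)^{k+2}}\,(n+1)\,|\Sp^k|.
\]
\end{theorem}

Wang and Xie \cite{WX} obtained further gaps from the heat trace, with emphasis on $k=2$. Related bounds for the codimension in terms of the area are due to Colding and Minicozzi \cite{CM1,CM2}.

The coefficient in Theorem \ref{geli} has order $k^{-2}$. On the other hand, $\lceil n/k\rceil$ equatorial disks can span $\mathbb{R}^n$, and $\lceil\frac{n+1}{k+1}\rceil$ equators can span $\mathbb{R}^{n+1}$. We show that in high dimensions these flat configurations give the true rate. In the ball we have:

\begin{theorem}\label{ball}
There is a universal constant $C$ such that every full free boundary minimal surface $\Sigma^k$ in $B^n$, $k\geq3$, satisfies
\[
|\Sigma|\geq\frac{n}{k+C\sqrt k}\,|D^k|.
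\]
\end{theorem}

Our main result removes the error term in the sphere or, what is the same, for free boundary minimal cones. It is the sharp form of the Cheng--Li--Yau inequality.

\begin{theorem}\label{sphere}
Let $\Sigma^k$ be a full closed minimal surface in $\Sp^n$. If $k\geq500$, then
\begin{equation}\label{sharp}
|\Sigma|\geq\frac{n+1}{k+1}\,|\Sp^k|.
\end{equation}
Equality holds if, and only if, $\Sigma$ is a union of equators $\Sp^k$ whose linear spans decompose $\mathbb{R}^{n+1}$ as a direct sum. For every $k\geq2$,
\begin{equation}\label{allk}
|\Sigma|\geq\frac{n+1}{k+1+\sqrt{2\pi(k+1)}}\,|\Sp^k|.
\end{equation}
\end{theorem}

The proofs give more. In Theorem \ref{ball} one may replace $n$ by the multiplicity of the Steklov eigenvalue $1$. In \eqref{sharp} and \eqref{allk} one may replace $n+1$ by the multiplicity of the Laplace eigenvalue $k$.

Some restriction on $k$ is needed in \eqref{sharp}, because the Veronese surface in $\Sp^4$ has area $6\pi<\frac53|\Sp^2|$. This surface turns out to be extremal for the inequality which holds in dimension two.

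\begin{theorem}\label{surfaces}
Let $\Sigma^2$ be a closed minimal surface in $\Sp^n$, and let $\sigma$ be the mean value of $\langle x,y\rangle^2$ on $\Sigma\times\Sigma$. Then
\[
|\Sigma|\geq\pi\Big(1+\frac1\sigma\Big),
\]
with equality if, and only if, $\Sigma$ is an equator or a Veronese surface. In particular, if $\int_\Sigma x\otimes x$ is a multiple of the identity, then $|\Sigma|\geq(n+2)\pi$.
\end{theorem}

The last hypothesis holds when the symmetries of $\Sigma$ act irreducibly on $\mathbb{R}^{n+1}$. Among such surfaces with $n\geq4$, of any topology, the Veronese surface is therefore the unique one of least area. This is predicted by Kusner's conjecture on the Willmore energy. The bound $6\pi$ was known for projective planes \cite{LY}, for surfaces in $\Sp^4$ with nonzero normal Euler number \cite{BK,CLW}, and for tori \cite{T}.

Brendle's theorem comes from an excess formula centered at one point $y\in\Sigma$. We weight this formula by the square of the reproducing kernel $K(x,y)$ of an eigenspace, and we integrate in $y$. Counting dimensions by means of a mean value inequality is classical, see \cite{L,CM1,GL}. However, a formula centered at $y$ sees only the half of the surface where $\langle x,y\rangle>0$. The main point is to recover the other half from the symmetry between $x$ and $y$. For \eqref{sharp} this is done by a two-point integral identity, Proposition \ref{twopoint}. The reflection used there is familiar from two-point maximum principles for hypersurfaces, as in \cite{B2}.

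\begin{remark}
These results do not determine the best constant $\varepsilon(k,n)$ in Theorem \ref{gap}, where fullness is not assumed. The surfaces attaining \eqref{sharp} with $n>k$ are disconnected, although the cones over them are connected. The number $500$ comes from our estimates and is not claimed to be optimal. We do not know whether the term $C\sqrt k$ can be dropped for large $k$, nor whether $|\Sigma|\geq(n+2)\pi$ holds for every full two-dimensional minimal surface in $\Sp^n$.
\end{remark}

\section{Excess formulas for eigenfunctions}

\noindent We begin with a form of Picone's identity which remains valid across the zero set of the denominator.

\begin{lemma}\label{picone}
Suppose that $\Delta f=-\lambda f$ and $\Delta t=-\lambda t$ on a Riemannian manifold. Let $N=t^3\psi$ with $\psi$ smooth, and put
\begin{align*}
\mathcal DN&=6\psi|\nabla t|^2+6t\langle\nabla t,\nabla\psi\rangle+t^2(\Delta\psi-2\lambda\psi),\\
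W&=f^2(4t\psi\nabla t+t^2\nabla\psi)-2t^2\psi f\nabla f.
\end{align*}
Then
\[
\dv W=f^2\,\mathcal DN-2\psi\,|t\nabla f-f\nabla t|^2 .
\]
Where $t\neq0$ we have $\mathcal DN=(\Delta N+\lambda N)/t$ and $W=\frac{f^2}{t}\nabla N-N\nabla\frac{f^2}{t}$.
\end{lemma}

\begin{proof}
Expanding the divergence gives
\[
\dv W=f^2\big(\mathcal DN-2\psi|\nabla t|^2\big)+4t\psi f\langle\nabla f,\nabla t\rangle-2t^2\psi|\nabla f|^2.
\]
The last two formulas follow from the product rule.
\end{proof}

From now on $t=\langle x,y\rangle$. We first work in the ball, with $k\geq3$, $|y|=1$ and $\lambda=0$. Put $m=\frac{k-2}{2}$, $\kappa=m(m+1)(m+2)$, and
\[
h(u)=(1-u)^{-m}-1-mu-\tfrac12m(m+1)u^2 .
\]
The quotient $h(u)/u^3$ is smooth and positive for $u<1$. Define
\[
L=1+|x|^2,\qquad u=\frac{2t}{L},\qquad F(x)=L^{-m}h(u).
\]
Thus $F$ is $|x-y|^{2-k}=(L-2t)^{-m}$ minus its Taylor polynomial of degree two in $t$.

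\begin{lemma}\label{F}
On any $k$-dimensional minimal surface in $\mathbb{R}^n\setminus\{y\}$,
\[
\mathcal DF\leq8\kappa\Big(L^{-m-3}+(m+3)\big(t+|x|^2|t|\big)L^{-m-4}\Big).
\]
\end{lemma}

\begin{proof}
Regard $F$ as a function of $(t,L)$. Its expansion in $t$ is
\begin{equation}\label{taylor}
F=\tfrac43\kappa\,t^3L^{-m-3}+\tfrac23\kappa(m+3)\,t^4L^{-m-4}+O(t^5).
\end{equation}
Where $t=0$ this gives $\mathcal DF=8\kappa L^{-m-3}|\nabla t|^2$, and the lemma holds. Assume $t\neq0$. Minimality gives $\Delta F=\Delta_0F-\mathcal H$, where
\begin{align*}
\Delta_0F&=2kF_L+F_{tt}+4tF_{tL}+4(L-1)F_{LL},\\
\mathcal H&=F_{tt}|y^\perp|^2+4F_{tL}\langle x^\perp,y^\perp\rangle+4F_{LL}|x^\perp|^2 .
\end{align*}
Since $\Delta_0(L-2t)^{-m}=0$, the function $\Delta_0F$ is a polynomial of degree two in $t$. It can therefore be read off from \eqref{taylor}:
\[
\Delta_0F=8\kappa\big(tL^{-m-3}+(m+3)t^2L^{-m-4}\big).
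\]
With $v=2x^\perp/L$ and $w=2y^\perp/L-uv$, the chain rule gives
\[
L^m\mathcal H=h''|w|^2-2(m+1)h'\langle v,w\rangle+m(m+1)h|v|^2 .
\]
We have $(1-u)h'=mh+\frac\kappa2u^2$ and $(1-u)h''=(m+1)h'+\kappa u$. Completing the square and using these two relations,
\[
\frac{L^m\mathcal H}{u}=\frac{h''}{u}\Big|w-(m+1)\frac{h'}{h''}v\Big|^2+(m+1)\kappa\Big(\frac{h'}{h''}-\frac u2\Big)|v|^2 .
\]
Now $h''$ is increasing and $h'(0)=h''(0)=0$. Hence $h''/u>0$, and $h'/h''$ lies between $0$ and $u$. The right hand side is then at least $-\frac12(m+1)\kappa|u||v|^2$, so that
\[
\mathcal H/t\geq-8\kappa(m+1)|x|^2|t|L^{-m-4}.\qedhere
\]
\end{proof}

As in \cite{B}, we meet the boundary condition by superposing dilations. Let $\mu=2\delta_1+k\,ds$ on $[0,1]$. For $\rho=|x|^2$ and $L_s=1+s^2\rho$, set
\begin{gather*}
w_0=\int sL_s^{-m-3}\,d\mu,\qquad w_1=(m+3)\int s^2L_s^{-m-4}\,d\mu,\\
w_2=(m+3)\rho\int s^4L_s^{-m-4}\,d\mu .
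\end{gather*}

\begin{proposition}\label{meanball}
Let $\Sigma^k$ be a free boundary minimal surface in $B^n$, $k\geq3$, with outward conormal $\nu$. Let $f$ be harmonic on $\Sigma$, with $\partial_\nu f=f$ on $\partial\Sigma$. For every $y\in\partial\Sigma$,
\[
|\Sp^{k-1}|\,f(y)^2\leq k(k+2)\int_\Sigma f^2\big(w_0+w_1t+w_2|t|\big).
\]
\end{proposition}

\begin{proof}
Let $N(x)=\int F(sx)s^{-2}d\mu(s)$. Then $N=t^3\psi$, where $\psi$ is smooth and positive on $\overline{B^n}\setminus\{y\}$. Lemma \ref{F}, applied to the minimal surfaces $s\Sigma$, gives
\begin{equation}\label{DNball}
\mathcal DN\leq8\kappa\big(w_0+w_1t+w_2|t|\big).
\end{equation}
Write $\partial_r=\langle x,D\rangle$ for the derivative along the position vector. An integration by parts in $s$ shows that $\partial_rN-N=2\partial_rF+(k-2)F$. On $\partial B^n$ we have $\partial_ru=0$, hence $\partial_rF=-mF$ and $\partial_rN=N$. Since $\nu=x$, the field $W$ of Lemma \ref{picone} is tangent to $\partial\Sigma$.

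Near $y$, the bound $|sx-y|^2\geq s|x-y|^2+(1-s)^2$ gives $N=O(|x-y|^{2-k})$ and
\[
DN=-2(k-2)\frac{x-y}{|x-y|^k}+O(|x-y|^{2-k}).
\]
Remove small half balls around the points of $\Sigma$ lying over $y$; all of them are boundary points. The flux of $W$ into the half ball at such a point $y'$ tends to $(k-2)|\Sp^{k-1}|f(y')^2$. We integrate Lemma \ref{picone}, use \eqref{DNball}, and keep only the point $y$. As $8\kappa=(k-2)k(k+2)$, the result follows.
\end{proof}

We turn to a closed minimal surface $\Sigma^k$ in $\Sp^n$, $k\geq2$, and take $\lambda=k$. On $\Sigma\times\Sigma$ put
\[
Z=1-t,\qquad\alpha=\nabla_xt,\qquad\beta=\nabla_yt .
\]
Let $y^\perp=y-tx-\alpha$ be the part of $y$ normal to $\Sigma$ at $x$, and let $x^\perp=x-ty-\beta$ be the part of $x$ normal to $\Sigma$ at $y$. For a function of $t$,
\begin{equation}\label{zonal}
\Delta_xN=N''|\alpha|^2-ktN',\qquad|\alpha|^2=1-t^2-|y^\perp|^2 .
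\end{equation}
Define
\[
g(t)=(1-t^2)^{-\frac k2-1}\int_{-1}^t(1-s^2)^{\frac k2}ds,\qquad G(t)=\int_0^t(t-s)g(s)\,ds,
\]
and let $I=g(0)$. The function $g$ is smooth and positive on $[-1,1)$, and $(1-t^2)g'=1+(k+2)tg$. It is increasing: for $t<0$, inserting the factor $s/t\geq1$ in the integral shows that $(k+2)|t|g\leq1$. Wallis' inequalities give
\begin{equation}\label{wallis}
\frac{\pi}{2(k+2)}<I^2<\frac{\pi}{2(k+1)} .
\end{equation}
The function $(1-t^2)G''-ktG'+kG$ has derivative $1$ and equals $I$ at $0$. Therefore
\begin{equation}\label{green}
(\Delta_x+k)G=t+I-g\,|y^\perp|^2 .
\end{equation}

\begin{lemma}\label{meansphere}
Let $N=G-N_*$, where either $N_*$ is a polynomial in $t$, or $k>6$ and $Z^2N_*$ is a polynomial in $t$. Assume that $N/t^3$ is smooth and nonnegative on $[-1,1)$. If $\Delta f=-kf$ and $y\in\Sigma$, then
\[
\frac{|\Sp^k|}{k+1}\,f(y)^2\leq\int_\Sigma f^2\,\mathcal DN .
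\]
\end{lemma}

\begin{proof}
Let $r=|x-y|$. Near a point $y'$ lying over $y$ we have $g=O(r^{-k-2})$ and $|y^\perp|=O(r^2)$. So $\mathcal DN$ is integrable by \eqref{green}. Also $N=o(r^{1-k})$ and $N'\sim\frac{2I}{k}r^{-k}$. Hence the flux of $W$ into a small ball at $y'$ tends to
\[
\frac{2I}{k}|\Sp^{k-1}|f(y')^2=\frac{|\Sp^k|}{k+1}f(y')^2 .
\]
Now integrate Lemma \ref{picone} as before.
\end{proof}

The next identity uses both variables. For $x\neq y$, let $R$ be the reflection of $\mathbb{R}^{n+1}$ which exchanges $x$ and $y$:
\[
Rv=v-Z^{-1}\langle v,x-y\rangle(x-y).
\]

\begin{proposition}\label{twopoint}
Let $k>6$, and let $K$ be a smooth symmetric function on $\Sigma\times\Sigma$ with $\Delta_xK=-kK$. Put $P=\nabla_xK$ and $Q=\nabla_yK$. Then
\[
\iint\Big(\frac{|P-RQ|^2}{Z^2}+\frac{|P\otimes\beta-\alpha\otimes Q|^2}{Z^3}\Big)=\iint K^2\,V,
\]
where
\[
V=\Big(\frac{3(k+2)}{Z^4}+\frac{k}{Z^3}\Big)|\alpha|^2+\frac{k(4+kt)}{2Z^2}-\frac{k(k+2)t}{Z^3}.
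\]
In particular, $\iint K^2V\geq0$.
\end{proposition}

\begin{proof}
All integrands below are $O(|x-y|^{-6})$, and all vector fields are $O(|x-y|^{-5})$. Since $k>6$, the set $Z=0$ contributes nothing when we integrate by parts.

Let $Y=Z^{-2}\beta$ and
\[
B=Z^{-2}\langle P,Q\rangle+2Z^{-3}\langle P,\alpha\rangle\langle Q,\beta\rangle .
\]
Derivatives in $x$ commute with derivatives in $y$, so
\[
\dv_x\big(\langle Q,Y\rangle P\big)=B+\tfrac12\big\langle Y,\nabla_y(|P|^2-kK^2)\big\rangle .
\]
We integrate over $\Sigma\times\Sigma$ and then integrate by parts in $y$. This gives
\begin{equation}\label{cross}
2\iint B=\iint(|P|^2-kK^2)\big(2Z^{-3}|\beta|^2-ktZ^{-2}\big).
\end{equation}
Note that $\langle P,RQ\rangle=\langle P,Q\rangle+Z^{-1}\langle P,\alpha\rangle\langle Q,\beta\rangle$. Expanding the squares and using the symmetry in $x$ and $y$, the left hand side of the proposition becomes
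\[
\iint\Big(2\big(Z^{-2}+Z^{-3}|\beta|^2\big)|P|^2-2B\Big).
\]
Put $\phi=(2+kt)Z^{-2}$. By \eqref{cross} and symmetry, this integral equals
\[
\iint\Big(\phi\,(|P|^2-kK^2)+2kK^2\big(Z^{-2}+Z^{-3}|\alpha|^2\big)\Big).
\]
Finally $|P|^2-kK^2=\frac12\Delta_xK^2$, and \eqref{zonal} gives
\[
\tfrac12\Delta_x\phi+2k\big(Z^{-2}+Z^{-3}|\alpha|^2\big)=V.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{ball}}

\noindent Let $E$ be the space of harmonic functions on $\Sigma$ with $\partial_\nu f=f$, and let $\|\cdot\|$ be the norm of $L^2(\partial\Sigma)$. The linear functions belong to $E$, so $d=\dim E\geq n$. Take an orthonormal basis $f_1,\dots,f_d$, and put
\begin{gather*}
K(x,y)=\sum_if_i(x)f_i(y),\qquad S(x)=K(x,x),\\
T(x)=\int_{\partial\Sigma}K(x,y)^2\langle x,y\rangle\,dy .
\end{gather*}
Then $\|K(x,\cdot)\|^2=S(x)$ and $\int_{\partial\Sigma}S=\int_\Sigma\sum_i|\nabla f_i|^2=d$. Apply Proposition \ref{meanball} to $f=K(\cdot,y)$ and integrate over $y\in\partial\Sigma$. By the Cauchy--Schwarz inequality,
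\begin{equation}\label{trace}
|\Sp^{k-1}|\frac{d^2}{|\partial\Sigma|}\leq k(k+2)\int_\Sigma\big(w_0S+w_1T+w_2|x|S\big).
\end{equation}

For $f\in E$ the function $f^2$ is subharmonic. Hence
\begin{equation}\label{inner}
\|f\|^2-k\int_\Sigma f^2=\frac12\int_\Sigma(1-|x|^2)\Delta f^2\geq0,
\end{equation}
and $r^{-k}\int_{\Sigma\cap B_r(0)}f^2$ is nondecreasing by the monotonicity formula. Thus $\int_{\Sigma\cap B_r(0)}S\leq d\,r^k/k$. For every nonnegative nonincreasing function $\zeta$ it follows that
\begin{equation}\label{radial}
\int_\Sigma\zeta(|x|)\,S\leq d\int_0^1\zeta(r)r^{k-1}dr .
\end{equation}
The term of \eqref{trace} containing $T$ is small because of a cancellation in each variable.

\begin{claim}\label{T}
We have $|T|\leq2k^{-1/2}|x|S$ and $\int_\Sigma T\leq10d/k^2$.
\end{claim}

\begin{proof}
Let $f,f'\in E$ and $v\in\mathbb{R}^n$. Green's formula for the functions $f$ and $f'\langle v,\cdot\rangle$ reads
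\begin{equation}\label{cubic}
\int_{\partial\Sigma}ff'\langle v,y\rangle=2\int_\Sigma f\,\langle\nabla f',v\rangle .
\end{equation}
By \eqref{inner}, the absolute value of this integral is at most $2k^{-1/2}|v|\,\|f\|\,\|f'\|$. This proves the first assertion. Differentiating $T$, it also gives
\[
|\nabla T|\leq2k^{-1/2}\Big(S+2S^{1/2}\big(\textstyle\sum_i|\nabla f_i|^2\big)^{1/2}\Big),
\]
so that $\int_\Sigma|\nabla T|\leq6d/k$. By \eqref{inner}, the Gram matrix of the $f_i$ in $L^2(\Sigma)$ has norm at most $1/k$. Therefore \eqref{cubic} and Bessel's inequality yield
\[
\int_{\partial\Sigma}T=\sum_{i,j}\Big|\int_{\partial\Sigma}f_if_j\,y\Big|^2=4\sum_{i,j}\Big|\int_\Sigma f_i\nabla f_j\Big|^2\leq\frac{4d}{k}.
\]
The second assertion follows from $k\int_\Sigma T=\int_{\partial\Sigma}T-\int_\Sigma\langle x,\nabla T\rangle$.
\end{proof}

It remains to estimate the weights. Below, $C$ denotes universal constants. Direct integration gives
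\[
\rho\,w_0=\frac{k}{k+2}\Big(1-(1+\rho)^{-m-2}\Big)+\frac{2\rho}{1+\rho}(1+\rho)^{-m-2}\leq1 .
\]
For $l\geq m+4$ we have $L_s^l\geq(1+ls^2\rho/3)^3$. Hence
\[
\int s^jL_s^{-l}\,d\mu\leq Ck\,(k\rho)^{-\frac{j+1}{2}},\qquad j=2,4.
\]
Viewing the weights as functions of $\rho$, we obtain
\[
0\leq w_1(1)\leq C\sqrt k,\qquad|w_1'|\leq C\sqrt k\,\rho^{-5/2},\qquad w_2\leq Ck^{-1/2}\rho^{-3/2}.
\]
In particular, Claim \ref{T} gives $|(w_1-w_1(1))T|\leq C(|x|^{-2}-|x|)S$. Using \eqref{radial} and Claim \ref{T} again, the integral in \eqref{trace} is at most
\[
\frac{d}{k-2}+\frac{Cd}{k^{3/2}}+Cd\Big(\frac1{k-2}-\frac1{k+1}\Big)+\frac{Cd}{\sqrt k\,(k-2)} .
\]
This is bounded by $\frac dk(1+Ck^{-1/2})$. Since $|\partial\Sigma|=k|\Sigma|$ and $|\Sp^{k-1}|=k|D^k|$, we conclude that $d\,|D^k|\leq(k+C\sqrt k)|\Sigma|$. \qed

\section{Proof of Theorem \ref{sphere}}

\noindent Now let $E$ be the space of solutions of $\Delta f=-kf$ on $\Sigma$. It contains the linear functions, so $d=\dim E\geq n+1$. Let $f_1,\dots,f_d$ be an orthonormal basis in $L^2(\Sigma)$, and put $K(x,y)=\sum_if_i(x)f_i(y)$. Then $\iint K^2=\int_\Sigma K(y,y)=d$. For $N$ as in Lemma \ref{meansphere}, we take $f=K(\cdot,y)$ and integrate in $y$:
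\begin{equation}\label{trace2}
\frac{|\Sp^k|}{k+1}\,\frac{d^2}{|\Sigma|}\leq\iint K^2\,\mathcal DN .
\end{equation}

\begin{proof}[Proof of \eqref{allk}]
Take $N=G-\frac I2t^2$. Then $N(0)=N'(0)=0$, and $N''=g-I$ has the sign of $t$. So Lemma \ref{meansphere} applies. By \eqref{zonal} and \eqref{green},
\[
\mathcal DN=1+\frac{(k+2)I}{2}\,t-\frac{g-I}{t}|y^\perp|^2\leq1+\frac{(k+2)I}{2}\,t .
\]
We bound $\iint K^2t$ by a commutator argument of the kind used for universal eigenvalue inequalities \cite{HS}. Let $X_i$ be the componentwise projection of the map $f_ix$ onto $E$. Then $\iint K^2t=\sum_i\int|X_i|^2$. The map $(\Delta+k)(f_ix)=2\nabla f_i-kf_ix$ is $L^2$-orthogonal to $X_i$, and $\langle\nabla f_i,x\rangle=0$. Therefore
\[
(k+4)\int|X_i|^2=\int\langle4f_ix+2\nabla f_i,X_i\rangle\leq\sqrt{16+4k}\,\Big(\int|X_i|^2\Big)^{1/2}.
\]
Hence $\iint K^2t\leq\frac{4d}{k+4}$, and the right hand side of \eqref{trace2} is at most $(1+2I)d$. By \eqref{wallis}, $2(k+1)I<\sqrt{2\pi(k+1)}$.
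\end{proof}

\begin{proof}[Proof of \eqref{sharp}]
Let $k\geq500$, and take
\[
N=G-\frac IkN_0,\qquad N_0=\frac{t^2(k+2t)}{2Z^2}.
\]
We compute
\begin{align*}
N_0''&=\frac{k+(2k+6)t}{Z^4},\\
N_0-tN_0'&=1+\frac{4t-2+(k+2)t^2}{2Z^2}-\frac{(k+2)t^2}{Z^3}.
\end{align*}
In particular $N(0)=N'(0)=N''(0)=0$, so $N/t^3$ is smooth. Let $V$ be as in Proposition \ref{twopoint}. Using \eqref{zonal}, and comparing the terms with and without $|\alpha|^2$, we find
\[
(\Delta_x+k)N_0=k+tV-kZ^{-2}|y^\perp|^2 .
\]
Together with \eqref{green}, this gives
\begin{equation}\label{key}
\mathcal DN=1-\frac Ik\,V-\frac{g-IZ^{-2}}{t}\,|y^\perp|^2 .
\end{equation}
Both sides are continuous functions of $t$ and $|\alpha|^2$, so \eqref{key} also holds at $t=0$.

\begin{claim}\label{signs}
For $t\in[-1,1)\setminus\{0\}$, both $N$ and $g-IZ^{-2}$ are nonzero and have the sign of $t$.
\end{claim}

Assume the claim for the moment. Then Lemma \ref{meansphere} applies to $N$. Combining \eqref{trace2}, \eqref{key} and Proposition \ref{twopoint}, we obtain
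\[
\frac{|\Sp^k|}{k+1}\,\frac{d^2}{|\Sigma|}\leq d-\iint\frac{g-IZ^{-2}}{t}\,K^2|y^\perp|^2\leq d .
\]
Since $d\geq n+1$, this proves \eqref{sharp}.

Suppose that equality holds. Then $K|y^\perp|=0$ wherever $0<t<1$. The space $E$ contains the coordinate functions, so $K(x,x)>0$. Hence $y^\perp=0$ for all $y$ near $x$, and the second fundamental form vanishes at $x$. Thus each of the $j$ components of $\Sigma$ is an equator, and equality in \eqref{sharp} means that $n+1=j(k+1)$. As $\Sigma$ is full, the spans of these equators form a direct sum. The converse is clear.
\end{proof}

\begin{proof}[Proof of Claim \ref{signs}]
By \eqref{wallis} and $k\geq500$,
\[
I<\tfrac1{17},\qquad(k-5)I>7,\qquad(k+2)I^2<2 .
\]
To compare $g$ with a function $q$, put $\Lambda=(1-t^2)^{\frac k2+1}(g-q)$. Then
\[
\Lambda'=(1-t^2)^{\frac k2}\Big(1+(k+2)tq-(1-t^2)q'\Big).
\]

First let $t>0$, and take $q=IZ^{-7}$. Then $\Lambda(0)=0$. Moreover $\Lambda'$ is a positive multiple of
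\[
Z^7-7I+(k-5)It\geq1-7I+\big((k-5)I-7\big)t>0 .
\]
So $g>IZ^{-7}>IZ^{-2}$. Since $N_0''\leq k(1+3t)Z^{-4}\leq kZ^{-7}$, we also get $N''>0$. Hence $N>0$.

Next let $t<0$, and take $q=I^2/(I-t)$. Then $\Lambda(-1)=\Lambda(0)=0$. On $(-1,0)$, $\Lambda'$ is a positive multiple of
\[
t\,\Big(I\big((k+2)I^2-2\big)+\big(1-(k+1)I^2\big)t\Big).
\]
This expression is positive near $0$ and changes sign at most once. It follows that $\Lambda\leq0$. Therefore, for $0<s\leq1$,
\[
g(-s)\leq\frac{I}{1+s/I}\leq\frac{I}{1+17s}<\frac{I}{(1+s)^2}.
\]
This settles the sign of $g-IZ^{-2}$. It also shows that
\[
N(-s)\leq\frac{Is^2}{2}\Big(\ell(s)-\frac{1-2s/k}{(1+s)^2}\Big),\qquad\ell(s)=2\int_0^1\frac{1-\tau}{1+17\tau s}\,d\tau .
\]
The function $1/\ell$ is a harmonic mean of positive affine functions of $s$, so it is concave. We have $\ell(0)=1$ and $\ell(1)=\frac{2}{289}(18\log18-17)<0.243$. Hence $1/\ell(s)\geq1+3.1s$. Finally,
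\[
(1+3.1s)(1-2s/k)>1+3s\geq(1+s)^2 ,
\]
and so $N(-s)<0$.
\end{proof}

\section{Proof of Theorem \ref{surfaces}}

\noindent Let $k=2$. Where $Z>0$, define
\[
\xi=\frac{y^\perp}{Z},\qquad\eta=\frac{Rx^\perp}{Z},\qquad a=|\xi|^2,\qquad b=|\eta|^2 .
\]
Thus $b(x,y)=a(y,x)$. By \eqref{zonal}, $\Delta_x\log Z=a-1$. Integrating this gives the excess formula
\begin{equation}\label{excess}
\int_\Sigma a(x,y)\,dx=|\Sigma|-4\pi\theta(y),
\end{equation}
where $\theta(y)\geq1$ is the number of points lying over $y$. In particular, $a$ is integrable on $\Sigma\times\Sigma$.

Since $\Delta_xt=-2t$, we have $\iint t=0$ and $\iint|\alpha|^2=2\iint t^2$. Hence
\[
\iint Z^2a=(1-3\sigma)|\Sigma|^2,\qquad\iint Z^2=(1+\sigma)|\Sigma|^2 .
\]
Put $a_0=\frac{1-3\sigma}{1+\sigma}\geq0$, $\tilde a=a-a_0$ and $\tilde b=b-a_0$. Then $\iint Z^2\tilde a=0$.

\begin{claim}\label{identity}
We have
\[
\iint\Big((2+Z)|\xi-\eta|^2+Z^2\tilde a\tilde b\Big)=4\iint\tilde a .
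\]
\end{claim}

\begin{proof}
Fix $x$, and let $\Pi$ be the orthogonal projection onto the normal space of $\Sigma\subset\Sp^n$ at $x$. Then $\xi=\Pi y/Z$. Its derivative in $y$ in the direction $\beta$ is
\[
Z^{-1}\Pi\big(\beta+Z^{-1}|\beta|^2y\big)=Z^{-1}\Pi R\beta .
\]
Applying $R$ to $\beta=x-ty-x^\perp$ gives $R\beta=y-tx-Z\eta$. So this derivative equals $\xi-\Pi\eta$, and
\[
\langle\nabla_ya,\beta\rangle=2a-2\langle\xi,\eta\rangle=|\xi-\eta|^2+a-b .
\]
Using $|\beta|^2=2Z-(1+b)Z^2$ and $\dv_y\beta=-2t$, we get
\begin{align*}
\dv_y\big((2+Z)\tilde a\beta\big)={}&(2+Z)\big(|\xi-\eta|^2+a-b\big)+Z^2\tilde a\tilde b\\
&-4\tilde a+(3+a_0)Z^2\tilde a .
\end{align*}
Multiply by a cutoff function of $Z/\epsilon$ which vanishes for $Z<\epsilon$ and equals $1$ for $Z>2\epsilon$. Then integrate over $\Sigma\times\Sigma$. The term with $a-b$ cancels by symmetry. Since $|\beta|^2\leq2Z$, the error from the cutoff is at most a constant times the integral of $|\tilde a|$ over $\{Z<2\epsilon\}$. This tends to $0$ with $\epsilon$. Also $Z^2\tilde b$ is bounded and $\iint Z^2\tilde a=0$, and the claim follows.
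\end{proof}

As $Z|\xi|\leq1$ and $Z|\eta|\leq1$, we have $Z|a-b|\leq2|\xi-\eta|$. Therefore
\[
Z^2\tilde a\tilde b\geq\tfrac14Z^2(\tilde a+\tilde b)^2-|\xi-\eta|^2 .
\]
By Claim \ref{identity} and \eqref{excess},
\[
\iint\Big(|\xi-\eta|^2+\tfrac14Z^2(\tilde a+\tilde b)^2\Big)\leq4|\Sigma|\big((1-a_0)|\Sigma|-4\pi\big).
\]
Since $1-a_0=\frac{4\sigma}{1+\sigma}$, the inequality of the theorem follows. If $\int_\Sigma x\otimes x$ is a multiple of the identity, then $\sigma=\frac1{n+1}$. So the equator ($\sigma=\frac13$) and the Veronese surface ($\sigma=\frac15$) attain equality.

Conversely, suppose that equality holds. Then $a\equiv a_0$ and $|\Sigma|=4\pi/(1-a_0)$. Letting $y\to x$, we see that the second fundamental form satisfies $|A(v,v)|^2=a_0$ for all unit vectors $v$. So the Gauss curvature of $\Sigma$ is the constant $1-2a_0$.

Fix $y$, and put $\omega=\frac12\sqrt{1+a_0}$ and $\gamma=\frac{1-3a_0}{1+a_0}$. Near $y$, define $r\geq0$ by $2\omega^2Z=\sin^2(\omega r)$. The equations $|\nabla Z|^2=2Z-(1+a_0)Z^2$ and $\Delta Z=2t$ become
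\[
|\nabla r|=1,\qquad\Delta r=\omega\big(\cot(\omega r)-\gamma\tan(\omega r)\big).
\]
By the Riccati equation, the Gauss curvature equals
\[
-\partial_r\Delta r-(\Delta r)^2=\omega^2\big(1+3\gamma+\gamma(1-\gamma)\tan^2(\omega r)\big).
\]
This is constant only if $\gamma\in\{0,1\}$, that is, $a_0\in\{0,\frac13\}$. If $a_0=0$, then $\Sigma$ is totally geodesic with area $4\pi$, so it is an equator. If $a_0=\frac13$, then $|\Sigma|=6\pi$, and $\Sigma$ is connected by \eqref{excess} applied to each component. By Gauss--Bonnet it is a projective plane of curvature $\frac13$. Calabi's theorem \cite{C} states that a minimal $2$-sphere of constant curvature in $\Sp^n$ is congruent to the standard immersion by spherical harmonics. Applied to the double cover, it shows that $\Sigma$ is a Veronese surface. \qed

\end{document}
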